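\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin={25mm,25mm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\kz}{\mathrm{kz}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Critically finite maps and quasi-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Crass conjectured that every finite complex reflection group commutes with a holomorphic self-map of projective space whose critical set is the union of the reflecting hyperplanes. We prove this conjecture. The components of the maps are quasi-invariants, and the absence of base points comes from freeness of reflection multiarrangements. For irreducible groups of rank at least three we determine all such maps.

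We also prove that the maps satisfy Axiom A and that almost every orbit converges to a superattracting fixed point. As an application, Klein's form problem for any reflection group is solved by radicals and iterations which converge almost everywhere.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a finite complex reflection group acting without nonzero fixed vectors in a space $V$ of dimension $N\ge 2$. Holomorphic self-maps of $\PP(V)$ with such a symmetry were used by Doyle and McMullen \cite{DM}, who solved the quintic by iterating a map with icosahedral symmetry. An algorithm of this kind requires one to know where almost every orbit goes, and in \cite{DM} this follows from finiteness of the critical orbits. In higher dimensions a map is called {\it critically finite} if the forward images of its critical hypersurface form an algebraic set. The dynamics of these maps was studied by Forn\ae ss and Sibony \cite{FS}, Ueda \cite{Ued} and Astorg \cite{As}, among others. Examples are difficult to construct.

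For the symmetric group $S_{N+1}$ Crass \cite{C05} found an equivariant map of degree $N+2$ whose critical set is exactly the union of the mirrors. Each mirror is mapped to itself, so the map is critically finite. Ueno \cite{Uen} proved that these maps satisfy Axiom A and that the basins of their superattracting points have full measure. Many more maps related to the same arrangement were obtained by Koch \cite{K} from Teichm\"uller theory. Crass conjectured that {\it every complex reflection group admits an equivariant holomorphic map which is critical exactly on the mirrors} (see \cite{C11}). He confirmed this in \cite{C11} for the Valentiner group $G_{27}$ by finding a map of degree 31, which he used to solve the sextic. To our knowledge the general case has remained open.

Our tools come from the theory of arrangements. A polynomial map $V\to V$ is the same thing as a polynomial vector field. For real $W$, Yoshinaga \cite{Y} used K.~Saito's primitive derivation to produce an invariant field whose partial derivatives form a basis of a module of logarithmic vector fields. Hoge, Mano, R\"ohrle and Stump \cite{HMRS} extended this to well-generated groups. Abe, Enomoto, Feigin and Yoshinaga \cite{AEFY} then identified invariant logarithmic fields of an arbitrary reflection group with copies of $V^*$ among the quasi-invariants. This allowed them to describe the logarithmic modules by means of the results of Berest and Chalykh \cite{BC} on rational Cherednik algebras.

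We use this identification to prove the conjecture (Section \ref{exist}). Let $W$ be irreducible with arrangement of mirrors $\A$, and let $m$ be an invariant multiplicity function. Write $\alpha_H$ for an equation of $H\in\A$ and $n_H$ for the order of its pointwise stabiliser. We show that an equivariant homogeneous map $F$ such that
\begin{equation}\label{type}
F^{-1}(0)=\{0\},\qquad \det dF=a\prod_{H\in\A}\alpha_H^{m_Hn_H},\quad a\in\C^\times,
\end{equation}
exists if and only if the KZ twist associated with $m$ fixes $V$. The map is then unique up to a scalar, and its components are quasi-invariants. The condition on $m$ defines a lattice of finite index, and the conjecture follows by an argument which is the same for all groups.

In Section \ref{lattice} we compute this lattice for $N\ge3$. Every $m$ occurs, apart from one congruence for $G_{31}$ and one for $G(r,p,N)$ with $1<p<r$.

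In Section \ref{dyn} we describe the dynamics. The non-wandering set has one hyperbolic piece for each nonzero flat of $\A$, and almost every orbit converges to a fixed point given by a one-dimensional flat. This yields an iterative solution of the form problem for $W$.

\section{Preliminaries on quasi-invariants and equivariant maps}

Let $W\subset GL(V)$ be a finite complex reflection group with $V^W=0$, and let $S=SV^*$. We keep the notation $\A$, $\alpha_H$, $n_H$, and we write $W_H$ for the cyclic group fixing $H$ pointwise. A {\it flat} is an intersection of mirrors, the space $V$ included. For a flat $X$ put $X^\circ=X\setminus\bigcup_{H\not\supseteq X}H$. Let $X^\perp$ be its orthogonal complement for a fixed $W$-invariant Hermitian product.

A homogeneous polynomial map $F\colon V\to V$ of positive degree is {\it nondegenerate} if $F^{-1}(0)=\{0\}$. It is then finite and surjective, and it induces a holomorphic self-map $f$ of $\PP(V)$ with critical divisor $\det dF=0$. Every non-constant holomorphic self-map of $\PP(V)$ arises in this way. We call $F$ {\it equivariant} if $F(wx)=wF(x)$ for all $w\in W$. Such a map sends every flat into itself.

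A {\it multiplicity} is a $W$-invariant function $m\colon\A\to\mathbb Z_{\ge0}$. A homogeneous equivariant map satisfying \eqref{type} will be called a {\it map of type $m$}. Its degree is $c(m)+1$, where
$$
c(m)=\frac1N\sum_{H\in\A}m_Hn_H .
$$

We identify $F=(F_1,\dots,F_N)$ with the vector field $\sum F_i\partial_i$, so that equivariant maps become invariant fields. Consider the modules of logarithmic vector fields
$$
D_m=\{F\colon \alpha_H^{m_Hn_H+1}\mid\alpha_H\circ F\ \text{ for all }H\},\qquad
\widetilde D_m=\{F\colon \alpha_H^{m_Hn_H}\mid\alpha_H\circ F\ \text{ for all }H\}.
$$
By Saito's criterion \cite{Sa,Z}, fields $\theta_1,\dots,\theta_N\in\widetilde D_m$ form an $S$-basis if and only if their determinant is a nonzero constant multiple of $\prod\alpha_H^{m_Hn_H}$.

If $F$ is equivariant, then $\alpha_H\circ F$ transforms under $W_H$ by the same faithful character as $\alpha_H$. Therefore, unless $\alpha_H\circ F=0$,
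\begin{equation}\label{order}
\operatorname{ord}_H(\alpha_H\circ F)\equiv1\pmod{n_H}.
\end{equation}
In particular $\widetilde D_m^W=D_m^W$.

The space $Q_m$ of {\it quasi-invariants} consists of those $p\in S$ for which $\alpha_H^{m_Hn_H}$ divides $p-sp$ for all $H\in\A$ and $s\in W_H$. Each invariant function $m\colon\A\to\mathbb Z$ also determines a permutation $\kz_m$ of the irreducible representations of $W$, called the KZ twist \cite{Op,BC}. We need only the following properties of these objects.

\begin{theorem}\label{input}
Let $W$ be irreducible and let $m$ be a multiplicity.
\begin{itemize}
\item[(1)] {\rm\cite[Theorem 3.4]{AEFY}} Sending $F$ to the map $\beta\mapsto\beta\circ F$ gives an isomorphism $D_m^W\cong\Hom_W(V^*,Q_m)$.
\item[(2)] {\rm\cite[Theorem 3.12]{AEFY}} The $S$-module $\widetilde D_m$ has a basis of $N$ homogeneous fields of degree $c(m)$. Their linear span $U_m$ is isomorphic to $\kz_{-m}(V)$ as a $W$-module.
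\item[(3)] {\rm\cite[Section 7]{BC}} One has $\kz_k\circ\kz_{k'}=\kz_{k+k'}$ for all invariant $k,k'\colon\A\to\mathbb Z$.
\end{itemize}
\end{theorem}

By part (3), the group of invariant integer functions on $\A$ acts on a finite set. Hence the stabiliser
$$
\Lambda_W=\{k\colon \kz_k(V)\cong V\}
$$
is a subgroup of finite index.

\section{Existence and uniqueness results}\label{exist}

We begin by translating condition \eqref{type} into a statement about logarithmic vector fields. In the next two propositions $W$ may be reducible.

\begin{proposition}\label{necessary}
Let $F$ be a nondegenerate equivariant map such that $\det dF$ vanishes only on the mirrors. Then $F$ has type $m$ for some multiplicity $m$. Moreover, $F\in D_m^W$, and $\partial_1F,\dots,\partial_NF$ form a basis of $\widetilde D_m$.
\end{proposition}

\begin{proof}
Fix $H\in\A$ and choose coordinates with $x_1=\alpha_H$. Write $F_1=x_1^eu$ with $u|_H\ne0$. By \eqref{order} we have $e=m_Hn_H+1$ for an integer $m_H\ge0$, which depends only on the orbit of $H$. Expansion along the first row gives
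$$
\det dF\equiv e\,x_1^{e-1}\,u\,\det(\partial_jF_i)_{i,j\ge2}\pmod{x_1^e}.
$$
On $H$ the last determinant is the Jacobian of the finite map $F|_H\colon H\to H$, so it does not vanish identically. Thus $\det dF$ has order exactly $m_Hn_H$ along $H$. This proves that $F$ has type $m$ and lies in $D_m^W$. Since $\alpha_H\circ\partial_iF=\partial_i(\alpha_H\circ F)$, the fields $\partial_iF$ belong to $\widetilde D_m$. They form a basis by Saito's criterion.
\end{proof}

The converse is the point where freeness excludes base points.

\begin{proposition}\label{sufficient}
Let $F$ be a homogeneous equivariant map such that $\partial_1F,\dots,\partial_NF$ form a basis of $\widetilde D_m$. Let $X$ be a flat and $v\in X^\circ$. Then
\begin{itemize}
\item[(1)] $dF_v$ maps $X$ isomorphically onto $X$;
\item[(2)] $dF_v(X^\perp)=0$, provided that $m_H\ge1$ for all $H\supseteq X$.
\end{itemize}
Furthermore, $F$ is a map of type $m$.
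\end{proposition}

\begin{proof}
The reflections whose mirrors contain $X$ generate a group with fixed space $X$. This group commutes with $dF_v$, so $dF_v$ preserves both $X$ and $X^\perp$.

Put $g=\prod_{H\not\supseteq X}\alpha_H^{m_Hn_H}$, so that $g(v)\ne0$. For $\xi\in X$ the field $x\mapsto g(x)\xi$ belongs to $\widetilde D_m$. Hence it equals $\sum a_i\,\partial_iF$ for some $a_i\in S$. Evaluating at $v$ we see that $\xi$ lies in the image of $dF_v$. As $dF_v$ preserves the decomposition $V=X\oplus X^\perp$, this gives (1).

Under the assumption of (2) we have $\alpha_H\circ dF_v=0$ for all $H\supseteq X$. So the image of $dF_v$ is contained in $X$, and $dF_v(X^\perp)\subseteq X\cap X^\perp=0$.

Finally, any $v\ne0$ lies in $X^\circ$ for some flat $X$. By Euler's identity and (1),
$$
(\deg F)\,F(v)=dF_v(v)\ne0 .
$$
Thus $F$ is nondegenerate. The formula for $\det dF$ is Saito's criterion.
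\end{proof}

\begin{theorem}\label{criterion}
Let $W$ be irreducible and let $m$ be a multiplicity. The following conditions are equivalent:
\begin{itemize}
\item[(1)] $m\in\Lambda_W$;
\item[(2)] $D_m^W$ contains a nonzero field of degree $c(m)+1$;
\item[(3)] $Q_m$ contains a copy of $V^*$ in degree $c(m)+1$;
\item[(4)] there exists a map of type $m$.
\end{itemize}
If they hold, then the map of type $m$ is unique up to a scalar. It is the field in {\rm(2)}, and its components span the copy of $V^*$ in {\rm(3)}.
\end{theorem}

\begin{proof}
Conditions (2) and (3) are equivalent by Theorem \ref{input}(1). By Theorem \ref{input}(2), the component of degree $c(m)+1$ in $D_m^W=\widetilde D_m^W$ is
$$
(V^*\otimes U_m)^W=\Hom_W(V,U_m).
$$
This space is one-dimensional if $m\in\Lambda_W$, and it is zero otherwise. So (1) is equivalent to (2), and the field in (2) is unique up to a scalar.

Let $F$ be this field. For $\xi\in V$ the derivative $\partial_\xi F$ lies in $\widetilde D_m$ and has degree $c(m)$, hence $\partial_\xi F\in U_m$. The map $\xi\mapsto\partial_\xi F$ is a nonzero homomorphism of $W$-modules $V\to U_m$. It is bijective because $V$ is irreducible and $\dim U_m=N$. Therefore $\partial_1F,\dots,\partial_NF$ form a basis of $\widetilde D_m$, and $F$ has type $m$ by Proposition \ref{sufficient}.

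Conversely, a map of type $m$ has degree $c(m)+1$, and it lies in $D_m^W$ by Proposition \ref{necessary}.
\end{proof}

We can now establish Crass's conjecture.

\begin{theorem}\label{main}
Let $W\subset GL(V)$ be any finite complex reflection group with $V^W=0$ and $\dim V\ge2$. There exists a holomorphic map $f\colon\PP(V)\to\PP(V)$ which commutes with $W$ and whose critical set is exactly $\bigcup_{H\in\A}\PP(H)$. It maps each $\PP(H)$ onto itself, so it is critically finite.
\end{theorem}

\begin{proof}
Let $W=\prod W_i$ and $V=\bigoplus V_i$ be the decomposition into irreducible factors. Since each $\Lambda_{W_i}$ has finite index, some positive constant function $k$ belongs to all of them. Let $c_i$ be the positive integer $c(k)$ computed for $W_i$, and put $c=\prod c_i$. The constant multiplicity $kc/c_i$ lies in $\Lambda_{W_i}$, so Theorem \ref{criterion} provides a map $F^{(i)}\colon V_i\to V_i$ of this type. All these maps have degree $c+1$. Their product $F$ is homogeneous, equivariant and nondegenerate, and $\det dF$ vanishes exactly on the mirrors. Each restriction $F|_H\colon H\to H$ is nondegenerate, hence surjective.
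\end{proof}

The cases $W=S_{N+1}$ and $W=G_{27}$ of Theorem \ref{main} are due to Crass \cite{C05,C11}. For well-generated $W$ and constant $m$ the field $F$ and its Jacobian are known from \cite{Y,HMRS}, where differentiation of $F$ is used to construct bases, as in the proof of Theorem \ref{criterion}. For those groups the additional point is that $F$ is nondegenerate.

\begin{example}
Let $W=G(r,1,N)$, $r\ge2$. Give the coordinate hyperplanes multiplicity $m_0$ and the other mirrors multiplicity $m_1$. Feigin, Wang and Yoshinaga \cite{FWY} showed that
$$
F_i=\int^{x_i}t^{r(m_0-m_1)}\prod_{j=1}^N(t^r-x_j^r)^{m_1}\,dt,\qquad\text{where }\int^xt^k\,dt=\frac{x^{k+1}}{k+1},
$$
defines a nonzero element of $D_m^W$. It has degree $c(m)+1$, so it is the map of type $m$. For $G(3,1,2)$ and $m=1$ we get, up to a scalar,
$$
F=\big(x_1^4(x_1^3-7x_2^3),\ x_2^4(x_2^3-7x_1^3)\big),\qquad \det dF=-196\,x_1^3x_2^3(x_1^3-x_2^3)^2 .
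$$
\end{example}

\section{The primitive derivation and admissible multiplicities}\label{lattice}

In this section $W$ is irreducible and $N\ge3$. Then there is no difference between projective and linear equivariance.

\begin{lemma}\label{lift}
Let $F$ be a nondegenerate map such that the induced map of $\PP(V)$ commutes with $W$. Then $F$ is equivariant.
\end{lemma}

\begin{proof}
We have $F(wx)=\chi(w)\,wF(x)$ for a character $\chi$ of $W$. Let $s$ be a reflection with mirror $H$. Then $F(H)$ lies in the eigenspace of $s$ with eigenvalue $\chi(s)^{-1}$. If $\chi(s)\ne1$, this eigenspace has dimension at most one. This is impossible, since $F$ is finite and $\dim H\ge2$. So $\chi=1$.
\end{proof}

Suppose that $W$ is well-generated, with highest degree $h$. Then $\sum_Hn_H=Nh$, that is, $c(1)=h$. Covariant differentiation along K.~Saito's primitive derivation lowers degrees by $h$ and gives a bijection $D_1^W\to D_0^W$ (see \cite{HMRS,ARSY} and \cite[Theorem 4.3]{AEFY}). The preimage of the Euler field has degree $h+1$. By Theorem \ref{criterion},
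\begin{equation}\label{one}
1\in\Lambda_W\quad\text{for well-generated }W.
\end{equation}
For the remaining steps we use the Shephard--Todd classification, see \cite{LT}.

\begin{proposition}\label{wellgen}
If $W$ is well-generated, then $\Lambda_W$ contains every multiplicity.
\end{proposition}

\begin{proof}
If $\A$ is a single orbit, this follows from \eqref{one}. Otherwise $W$ is $G(r,1,N)$, $G_{26}$ or $G_{28}$, and there are two orbits. For one of the orbits $\mathcal C$, the groups $W_H$ with $H\in\mathcal C$ generate the normal subgroup $W'=G(r,r,N)$, $G_{25}$ or $G(2,2,4)$, respectively. It is irreducible and well-generated, and its set of mirrors is $\mathcal C$.

Let $F$ be the map of type $1$ for $W'$. For $w\in W$ the map $wFw^{-1}$ is again of type $1$ for $W'$, so it is proportional to $F$. By Lemma \ref{lift}, $F$ is $W$-equivariant. Hence the characteristic function of $\mathcal C$ belongs to $\Lambda_W$. Together with the constant function $1$ it generates all invariant integer functions.
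\end{proof}

\begin{proposition}\label{badly}
\begin{itemize}
\item[(1)] Let $W=G(r,p,N)$ with $1<p<r$. A multiplicity $m$ lies in $\Lambda_W$ if and only if its value $m_0$ on the coordinate hyperplanes is divisible by $p$.
\item[(2)] Let $W=G_{31}$. A multiplicity $m$ lies in $\Lambda_W$ if and only if it is even.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $m_1$ be the value of $m$ on the other orbit. Then $c(m)=m_0r/p+m_1r(N-1)$. If $p\mid m_0$, the map of type $(m_0/p,m_1)$ for $G(r,1,N)$ has type $m$ for $W$.

Conversely, let $F$ have type $m$. The first coordinate axis $\C e_1$ is a flat, so $F(e_1)$ is a nonzero multiple of $e_1$. The group $W$ contains $\operatorname{diag}(\zeta,\zeta^{-1},1,\dots,1)$, where $\zeta=e^{2\pi i/r}$. Equivariance gives $\zeta^{c(m)+1}=\zeta$. Thus $r\mid c(m)$, which means that $p\mid m_0$.

(2) The group has rank $4$ and one orbit of $60$ mirrors with $n_H=2$, so $c(m)=30m$. It contains the scalar $i$. If a map of type $m$ exists, then $4\mid30m$, so $m$ is even.

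It remains to show that $2\in\Lambda_W$. The group $G_{31}$ is the centraliser in $W(E_8)$ of a regular element $w$ of order $4$, acting in $V=\ker(w-i)\subset\C^8$ (see \cite[Section 1]{Be}). Let $\widehat F$ be the map of type $2$ for $W(E_8)$. Its degree is $61$, so $w\widehat F(x)=\widehat F(ix)=i\widehat F(x)$ for $x\in V$. Therefore $\widehat F$ restricts to a nonzero $G_{31}$-equivariant map $F\colon V\to V$.

Every point of a mirror $H$ of $G_{31}$ has a nontrivial stabiliser in $W(E_8)$. Hence $H$ is contained in a mirror of $E_8$. The latter does not contain $V$, because $w$ is regular. So $\alpha_H$ is proportional to the restriction of a root $\alpha$. Since $\alpha^5$ divides $\alpha\circ\widehat F$, we get $F\in D_2^W$. As $\deg F=c(2)+1$, Theorem \ref{criterion} applies.
\end{proof}

Lemma \ref{lift}, Proposition \ref{necessary}, Theorem \ref{criterion} and the last two propositions give the following classification.

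\begin{theorem}\label{classification}
Let $W$ be irreducible of rank $N\ge3$. The non-constant holomorphic self-maps of $\PP(V)$ which commute with $W$ and have no critical points outside the mirrors are in bijection with the multiplicities $m$ such that
\begin{itemize}
\item[(1)] $p\mid m_0$ if $W=G(r,p,N)$ with $1<p<r$;
\item[(2)] $m$ is even if $W=G_{31}$.
\end{itemize}
There is no condition on $m$ for the other groups. The map corresponding to $m$ has degree $c(m)+1$ and critical divisor $\sum m_Hn_H\,\PP(H)$.
\end{theorem}

\begin{example}
For the exceptional groups $G_k$ of rank at least three, the least degree $d$ of an equivariant map whose critical set is the union of all the mirrors is as follows.
$$
\begin{array}{c||ccccccccccccccc}
\hline
k&23&24&25&26&27&28&29&30&31&32&33&34&35&36&37\\
\hline
d&11&15&13&19&31&13&21&31&61&31&19&43&13&19&31\\
\hline
\end{array}
$$
In each case the map of this degree is unique. For $G_{27}$ it is the map found in \cite{C11}.
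\end{example}

\section{Dynamics}\label{dyn}

Let now $W$ be any group as in Theorem \ref{main}. Let $F$ be a map of type $m$ with $m_H\ge1$ for all $H$. By Proposition \ref{necessary}, the conclusions of Proposition \ref{sufficient} hold for $F$. We study the induced map $f$ of $\PP=\PP(V)$, which we equip with the Fubini--Study metric.

Put $\delta_H([x])=|\alpha_H(x)|/\|x\|$. The polynomial $\alpha_H\circ F$ is divisible by $\alpha_H^2$, and $\|F\|$ is bounded below on the unit sphere. Hence $\delta_H\circ f\le C\delta_H^2$ for some $C>0$ and all $H$. With $\eta=1/(2C)$ we get
\begin{equation}\label{trap}
\delta_H(z)\le\eta\quad\Longrightarrow\quad\delta_H(f(z))\le\tfrac12\delta_H(z).
\end{equation}
So for each $z$ and $H$, either $\delta_H(f^kz)\to0$ or $\delta_H(f^kz)>\eta$ for all $k\ge0$.

For a nonzero flat $X$ let $B_X$ be the set of those $z$ for which $\delta_H(f^kz)\to0$ precisely when $H\supseteq X$. This is a Borel set with $f^{-1}(B_X)=B_X$. Define
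\begin{equation}\label{J}
J_X=B_X\cap\PP(X)=\{z\in\PP(X)\colon\delta_H(f^kz)\ge\eta\ \text{ for all }k\ge0,\ H\not\supseteq X\}.
\end{equation}
It is a compact subset of $\PP(X^\circ)$.

\begin{lemma}\label{partition}
The sets $B_X$ form a partition of $\PP$. All limit points of orbits in $B_X$ lie in $J_X$. If $\dim X=1$, then $B_X$ is open and $f^k\to\PP(X)$ locally uniformly on $B_X$.
\end{lemma}

\begin{proof}
Given $z$, let $X$ be the intersection of the mirrors with $\delta_H(f^kz)\to0$. The limit points of the orbit lie in $\PP(X)$, so $X\ne0$. If $H\supseteq X$, then $\alpha_H$ is a linear combination of the equations of these mirrors, so $\delta_H(f^kz)\to0$. Thus $z\in B_X$. The inequalities in \eqref{J} hold on $B_X$ and pass to limits, which gives the second claim.

If $\dim X=1$, then $z\in B_X$ if and only if for each $H\supseteq X$ there is $k$ with $\delta_H(f^kz)<\eta$. This condition is open, and the convergence is locally uniform by \eqref{trap}.
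\end{proof}

Fix a flat $X$ with $\dim X\ge2$, and write $g=f|_{\PP(X)}$ and $M=\PP(X^\circ)$. Since smaller flats are invariant, $g^{-1}(M)\subseteq M$. By Proposition \ref{sufficient}(1), $g$ is a local biholomorphism on $M$. As $g$ is proper, the maps $g^k\colon g^{-k}(M)\to M$ are unramified coverings.

The Kobayashi metric is the standard tool for such coverings, cf.\ \cite{FS,Uen}. We combine it with the dilation argument of Earle and Hamilton \cite{EH}.

\begin{proposition}\label{expand}
For every compact $K\subset M$ there are $a>0$ and $\lambda>1$ such that
$$
\|dg^k_z(v)\|\ge a\lambda^k\|v\|
$$
whenever $g^k(z)\in K$ and $v\in T_z\PP(X)$.
\end{proposition}

\begin{proof}
Choose $0<\varepsilon\le\eta/2$ so small that $K$ is contained in
$$
U=\{z\in\PP(X)\colon\delta_H(z)>\varepsilon\ \text{ for all }H\not\supseteq X\}.
$$
Since $V^W=0$, some mirror does not contain $X$. We regard $U$ as a bounded open set in the corresponding affine chart of $\PP(X)$. By \eqref{trap}, $U'=g^{-1}(U)$ lies in the compact set $K'\subset U$ given by $\delta_H\ge2\varepsilon$ for all $H\not\supseteq X$.

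Let $\kappa_U(z,v)$ be the infimum of $1/r$ over holomorphic maps $\varphi$ from the unit disc to $U$ with $\varphi(0)=z$ and $\varphi'(0)=rv$, $r>0$. Define $\kappa_{U'}$ in the same way. Discs lift along the covering $U'\to U$, so
$$
\kappa_{U'}(z,v)=\kappa_U(g(z),dg_z(v)).
$$
Since $U'$ is relatively compact in $U$, there is $t>0$ such that for every disc $\varphi$ in $U'$ the disc $\varphi+t(\varphi-\varphi(0))$ lies in $U$. This gives $\kappa_{U'}\ge(1+t)\kappa_U$ on $U'$. If $g^k(z)\in U$, then $z,\dots,g^{k-1}(z)\in U'$, and therefore
$$
\kappa_U(g^k(z),dg^k_z(v))\ge(1+t)^k\kappa_U(z,v).
$$
Finally, $\kappa_U(z,v)$ is comparable with $\|v\|$ for $z\in K\cup K'$. The upper bound comes from small linear discs, and the lower bound from Cauchy's estimate.
\end{proof}

\begin{proposition}\label{periodic}
The set $J_X$ is nonempty and $g^{-1}(J_X)=J_X$. The backward $g$-orbit of each point of $J_X$ is dense in $J_X$, and so are the periodic points.
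\end{proposition}

\begin{proof}
The invariance is clear from the definition. For small $\varepsilon$ the set $K'$ of the previous proof is nonempty and satisfies $g^{-1}(K')\subseteq K'$. The decreasing nonempty compact sets $g^{-k}(K')$ have intersection $J_X$.

Let $y,z\in J_X$ and let $B\subset M$ be a small closed ball centred at $y$. Since $M$ is connected, there is a compact $K\subset M$ in which any point of $J_X$ can be joined to any point of $B$ by a path of uniformly bounded length. Lift a path from $g^k(z)$ to $y$ under $g^k$, starting at $z$, and continue the resulting inverse branch over $B$. By Proposition \ref{expand}, this branch maps $B$ into a ball of radius $O(\lambda^{-k})$ about $z$. In particular, the preimages of $y$ accumulate at $z$.

If $y=z$ and $k$ is large, the branch maps $B$ into itself. It then has a fixed point, at distance $O(\lambda^{-k})$ from $z$. This is a periodic point of $g$ in $M$, so it belongs to $J_X$.
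\end{proof}

The next proof uses a rescaling in the spirit of Zalcman \cite{Za} at a point of Lebesgue density.

\begin{proposition}\label{null}
If $\dim X\ge2$, then $B_X$ has Lebesgue measure zero in $\PP$.
\end{proposition}

\begin{proof}
{\it Step 1: expansion near $J_X$.} On $\PP\setminus\PP(X^\perp)$ let $E^s$ be the kernel of the differential of the linear projection onto $\PP(X)$, and let $E^u$ be its orthogonal complement. Write $v=v^u+v^s$ accordingly. On $J_X$ the bundle $E^u$ is tangent to $\PP(X)$, and $df(E^s)=0$ by Proposition \ref{sufficient}(2).

By Proposition \ref{expand} there is an iterate $\phi$ of $f$ such that, over $J_X$, the vector $w=d\phi(v)$ satisfies $w^s=0$ and $\|w^u\|\ge4\|v^u\|$. By continuity there is a neighbourhood $O$ of $J_X$ over which
$$
\|v^s\|\le\|v^u\|\quad\Longrightarrow\quad\|w^s\|\le\|w^u\|\ \text{ and }\ \|w^u\|\ge2\|v^u\| .
$$
Let $Y$ consist of the points of $B_X$ whose forward orbit stays in $O$. Then
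\begin{equation}\label{growth}
\|d\phi^k_z\|\ge2^k\qquad\text{for }z\in Y.
\end{equation}
By Lemma \ref{partition}, $B_X=\bigcup_kf^{-k}(Y)$. Preimages of null sets under $f$ are null, so it suffices to treat $Y$. Suppose that $Y$ has positive measure, and let $z\in Y$ be a point of density. We work in an affine chart containing $z$.

{\it Step 2: rescaling.} Fix $\rho>0$ such that a Fubini--Study ball of radius $2\rho$ is bounded in an affine chart. Let $r_k$ be the largest $r\le1$ such that
$$
\dist(\phi^j(z+t),\phi^j(z))\le\rho\qquad\text{for all }|t|\le r,\ 0\le j\le k .
$$
The sequence $r_k$ is positive and non-increasing. Cauchy's estimate and \eqref{growth} give $r_k=O(2^{-k})$. Hence $r_{k+1}\le\frac23r_k$ for infinitely many $k$.

For such $k$, maximality of $r_{k+1}$ provides $t$ with $|t|\le r_{k+1}$ and $\dist(\phi^{k+1}(z+t),\phi^{k+1}(z))=\rho$. Let $L$ be a Lipschitz constant of $\phi$. Then the maps
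$$
\psi_k(t)=\phi^k(z+r_kt),\qquad|t|<1,
$$
satisfy $\max_{|t|\le2/3}\dist(\psi_k(t),\psi_k(0))\ge\rho/L$. The image of each $\psi_k$ lies in a ball of radius $\rho$. By Montel's theorem, a subsequence converges locally uniformly to a holomorphic map $\psi$, which is not constant.

{\it Step 3: the image of $\psi$.} Let $H\supseteq X$. By \eqref{trap}, $\delta_H\circ f^k\to0$ uniformly in a neighbourhood of $z$. As $r_k\to0$, the image of $\psi$ lies in $\PP(X)$.

Now fix $t$ with $|t|<1$. Since $z$ is a point of density, there are $t_k\to t$ with $z+r_kt_k\in B_X$. The points $\psi_k(t_k)$ belong to $B_X$, so they satisfy the inequalities in \eqref{J}. Hence their limit $\psi(t)$ belongs to $J_X$.

Thus all the maps $g^k\circ\psi$ take values in $J_X$, which is bounded in an affine chart of $\PP(X)$. By Cauchy's estimate their derivatives at any given point are bounded in $k$. Proposition \ref{expand} then forces $d\psi=0$, a contradiction.
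\end{proof}

\begin{theorem}\label{dynamics}
Let $f$ be induced by a map of type $m$, where $m_H\ge1$ for all $H$.
\begin{itemize}
\item[(1)] For every flat $X$ with $\dim X\ge2$, the restriction of $f$ to $\PP(X)$ is critically finite, with critical set $\bigcup_{H\not\supseteq X}\PP(X\cap H)$.
\item[(2)] The non-wandering set of $f$ is the disjoint union of the sets $J_X$ over all nonzero flats. Over $J_X$ the differential $df$ expands $T\PP(X)$ and vanishes on its orthogonal complement. Periodic points are dense in the non-wandering set. Thus $f$ satisfies Axiom A.
\item[(3)] The Fatou set of $f$ is the union of the basins of the superattracting fixed points $\PP(L)$, where $L$ runs over the one-dimensional flats. It is open, dense and of full measure.
\end{itemize}
\end{theorem}

\begin{proof}
(1) There are no critical points in $\PP(X^\circ)$. If $v\in X\cap H$ with $H\not\supseteq X$, then $\alpha_H\circ dF_v=0$, so $dF_v|_X$ is not onto $X$. Each $X\cap H$ is mapped onto itself.

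(2) Let $z\in B_X\setminus J_X$. Then $\delta_H(z)>0$ for some $H\supseteq X$, while $\delta_H(f^kz)\to0$. So $z$ is not periodic. Choose $0<\varepsilon<\min(\eta,\delta_H(z))$. There are $k$ and a neighbourhood $O$ of $z$ such that $\delta_H>\varepsilon$ on $O$ and $\delta_H<\varepsilon$ on $f^k(O)$. By \eqref{trap}, $f^j(O)\cap O=\varnothing$ for $j\ge k$. After shrinking $O$ this holds for all $j\ge1$, so $z$ is wandering. The remaining claims follow from Propositions \ref{sufficient}, \ref{expand} and \ref{periodic}. For $\dim X=1$ the set $J_X$ is a fixed point at which $df=0$.

(3) By Lemma \ref{partition} and Proposition \ref{null}, the union of the basins $B_L$ is an open subset of the Fatou set and has full measure. In particular it is dense. So any Fatou component meets some $B_L$. Every limit of iterates on this component equals $\PP(L)$ on an open subset, hence everywhere. The component is therefore contained in $B_L$.
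\end{proof}

For $W=S_{N+1}$ and $m=1$, Theorem \ref{dynamics} was obtained by Crass \cite{C05} and Ueno \cite{Uen}.

\subsection{The form problem}

Klein's form problem asks to recover a point $x\in V$, up to the action of $W$, from the values of the basic invariants at $x$. We apply the construction which Doyle and McMullen \cite{DM} and Crass \cite{C11} used for the icosahedral and Valentiner groups.

\begin{corollary}\label{form}
Let $W$ be as in Theorem \ref{main}. For generic $x\in V$, a point of the orbit $Wx$ can be computed from the values of the basic invariants by rational operations, $N$ root extractions and $N-1$ passages to the limit of an iteration. The iterated maps are holomorphic self-maps of $\PP^{N-1},\dots,\PP^1$, with coefficients rational in the quantities already computed. Each iteration converges for an open set of initial points of full measure.
\end{corollary}

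\begin{proof}
Let $T(x)$ be the matrix whose columns form a basis of the invariant vector fields over $S^W$. Then $T(wx)=wT(x)$, and $T(x)$ is invertible outside the mirrors \cite[Chapter 6]{OT}. Take $F$ from the proof of Theorem \ref{main}. The map
$$
u\mapsto T(x)^{-1}F(T(x)u)
$$
does not change when $x$ is replaced by $wx$. So its coefficients are rational in the basic invariants. By Theorem \ref{dynamics}, almost every orbit of the induced projective map converges to a point $p_L(x)=T(x)^{-1}L$, where $L$ is a one-dimensional flat.

The basic invariants of $T(x)u$ are polynomials in $u$ and in the invariants of $x$. Their values on the line $p_L(x)$ determine the $W$-orbit of $L$. Since $p_L(wx)=p_{w^{-1}L}(x)$, we may assume that $L$ is a chosen representative of this orbit.

The same formula shows that the stabiliser of the rational map $p_L$ in $W$ is the setwise stabiliser $N_L$ of $L$. By Galois theory, the coordinates of $p_L$ generate $\C(V)^{N_L}$ over $\C(V)^W$. Let $\ell$ be a nonzero linear form vanishing on $L^\perp$, and let $W_L$ be the pointwise stabiliser of $L$. The group $N_L$ acts on $\ell$ by a character with kernel $W_L$. So $\C(V)^{W_L}=\C(V)^{N_L}(\ell)$, and $\ell$ is obtained by one root extraction.

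By Steinberg's theorem \cite{LT}, $W_L$ is a reflection group, and it has no nonzero fixed vectors in $L^\perp$. We now know the component of $x$ in $L$ and the $W_L$-invariants of its component in $L^\perp$. We proceed by induction on $N$. In rank one a single root extraction suffices.
\end{proof}

\section{Concluding Remarks}

For $N=2$ Lemma \ref{lift} fails. Theorems \ref{main} and \ref{dynamics} include this case, but Theorem \ref{criterion} does not classify the maps of $\PP^1$ whose lifts are equivariant only up to a character.

Theorem \ref{dynamics}(1) shows that every restriction of a reflection arrangement to a flat of dimension at least two is the critical set of a holomorphic map preserving each of its hyperplanes. It would be interesting to know whether any other irreducible arrangement of rank at least three has this property.

\end{document}
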